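# Arrhenius law for $p$-forms with a continuous potential, and its optimal remainder

Claude

*Autonomous unpublished manuscript*

**Abstract.** Le Peutrec, Nier and Viterbo proved that the exponentially small eigenvalues of the Witten Laplacian are governed by the bar code of the potential when the potential has finitely many critical values. They conjectured the same for all smooth or Lipschitz potentials. We prove this for every continuous potential on a closed manifold of dimension $n$, and we determine the size of the error. For a $C^r$ potential, the error on the logarithm of an eigenvalue is $O(\log\frac1h)$ if $n\le3$ or if the bar has degree $0$ or $n-1$. In all other cases it is $O(h^{-n/(n+r)})$, and this bound is optimal. In particular, the prefactor of a smooth potential need not be polynomially bounded from below. We also give a variational formula for the prefactors which is uniform under $C^0$ perturbations.

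## 1. Introduction

### 1.1 Motivations

Arrhenius law predicts that the logarithm of the lifetime of a metastable state is an energy barrier divided by the temperature $h$. For a diffusion in a landscape $f$, the inverse lifetimes are, up to a change of time scale, the small eigenvalues of the Witten Laplacian
$$\Delta_{f,h}=d_{f,h}d_{f,h}^*+d_{f,h}^*d_{f,h},\qquad d_{f,h}=e^{-f/h}(hd)e^{f/h},$$
acting on functions. In that case the exponential rates go back to Freidlin and Wentzell [FrWe], and bounds with polynomial losses to [HKS, Micl]. Sharp prefactors were obtained in [BGK, HKN, Mich] for Morse functions, and in [ABM, Del] for certain degenerate potentials.

On forms of higher degree, the small eigenvalues of a Morse function were counted in [Wit, HeSj]. Le Peutrec, Nier and Viterbo computed them for generic Morse functions in [LNV1]. The closest earlier work is their article [LNV2]. It shows that the exponential rates are twice the lengths of the bars in the persistence bar code of $f$. It assumes that $f$ is Lipschitz, and either subanalytic or smooth without critical points outside finitely many levels. The error on $\log\lambda$ is $o(1/h)$. Three of the problems left open there are the following.

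* The Main Conjecture [LNV2, §1.1 and §10 a)]: remove the finiteness assumption, for smooth or Lipschitz $f$.
* Problem b) of §10: define the operator and prove the law when $f$ is only continuous.
* Problem d) of §10: find a general formula for the prefactors which survives perturbations of $f$.

We solve the first two, with optimal error bounds, and we give a variational answer to the third.

### 1.2 General assumptions and notations

**The manifold.** $M$ is a connected closed Riemannian manifold of dimension $n$, orientable or not. A degree $p\in\{0,\dots,n-1\}$ is fixed, and coefficients are real. The function $f:M\to\mathbb R$ is continuous, with modulus of continuity $\omega_f$. For $r=j+\theta$ with $j\in\mathbb N$ and $0<\theta\le1$, the class $C^r$ consists of the functions whose derivatives of order $j$ are $\theta$-Hölder. Thus $r=1$ covers Lipschitz functions.

**The Witten Laplacian.** Set
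$$D^q=\{u\in L^2\Lambda^q:\ du\in L^2\},\qquad Z^q=\ker d|_{D^q},\qquad B^{q+1}=dD^q.$$
By Hodge theory, $B^{p+1}$ is closed and the *Green operator*
$$G:B^{p+1}\to L^2\Lambda^p/Z^p,\qquad du\mapsto[u],$$
is compact. Let $s_1(f,h)\ge s_2(f,h)\ge\dots$ be its singular values when both spaces carry the norms induced by $\|u\|_{f,h}=\|e^{-f/h}u\|_{L^2}$.

We give $d_{f,h}$ the domain $e^{-f/h}D^\bullet$. It is unitarily equivalent to $hd$ in the weighted spaces, so it is closed and densely defined, with closed range and square zero. Hence $\Delta_{f,h}$ is self-adjoint, and it is the operator of [LNV2] when $f$ is Lipschitz. The nonzero spectrum of $d_{f,h}^*d_{f,h}$ on $p$-forms consists of the eigenvalues
$$\lambda_k^{(p)}(f,h)=h^2s_k(f,h)^{-2},\qquad k\ge1 .$$
By the Hodge decomposition, the spectrum of $\Delta^{(q)}_{f,h}$ consists of $0$ with multiplicity $\dim H^q(M)$, of the $\lambda_k^{(q)}$ if $q<n$, and of the $\lambda_k^{(q-1)}$ if $q>0$.

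Only the norms depend on $f$. Therefore
$$|\log s_k(f,h)-\log s_k(g,h)|\le 2\|f-g\|_\infty/h. \tag{1}$$
This point of view is the Cheeger–Dodziuk principle [Dod]. Jammes [Jam] used it to prove that the Witten spectrum is $C^0$-continuous in the potential.

**The bar code.** The persistence module $t\mapsto H_p(\{f\le t\})$ has a bar code, with finitely many bars longer than any given $\varepsilon>0$ and with $\dim H_p(M)$ infinite bars [CSGO]. We ignore whether the endpoints belong to the bars. Let $\ell_1(f)\ge\ell_2(f)\ge\dots$ be the lengths of the finite bars, completed by zeros.

We use the stability theorem [CSGO]: the bars of two $\varepsilon$-interleaved filtrations can be matched so that endpoints move by at most $\varepsilon$ and unmatched bars have length at most $2\varepsilon$. In particular, each $\ell_k$ changes by at most $2\varepsilon$.

**The remainder.** With $\log_+=\max(\log,0)$, set
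$$\varrho_k(f,h)=\log_+s_k(f,h)-\frac{\ell_k(f)}h,\qquad\text{so that}\qquad \min\big(\lambda^{(p)}_k,h^2\big)=h^2e^{-2\ell_k/h-2\varrho_k}.$$

### 1.3 Results

**Theorem 1.1.** *There is a constant $C$, depending only on $M$, such that for all continuous $f$, all $h>0$, all $k\ge1$ and all $\delta\in\,]0,\frac12]$,*
$$|\varrho_k(f,h)|\le C\Big(\frac{\omega_f(\delta)}h+\delta^{-n}\Big).$$
*The term $\delta^{-n}$ can be replaced by $\log\frac1\delta$ if $p\in\{0,n-1\}$, and by $k\log\frac1\delta$ if $n=3$.*

Letting $h\to0$ and then $\delta\to0$ gives $\sup_k|\varrho_k|=o(1/h)$. Together with the description of the spectrum above, this proves the conjecture.

**Corollary 1.2.** *Let $f$ be continuous, let $0\le q\le n$, and let $\ell>0$ be different from the lengths of its bars. For small $h$, the eigenvalues of $\Delta_{f,h}^{(q)}$ in $[0,e^{-2\ell/h}]$, counted with multiplicity, are the following:*

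* *one zero eigenvalue for each infinite bar of degree $q$;*
* *one eigenvalue $\lambda(h)$ with $h\log\lambda(h)\to-2(b-a)$ for each finite bar $[a,b[$ of degree $q$ or $q-1$ with $b-a>\ell$.*

This qualitative statement can also be deduced from (1), the theorem of [LNV2] and the density of Morse functions. That route gives no rate. Our proof does not use the results of [LNV1, LNV2].

**Theorem 1.3.** *Let $f\in C^r(M)$ with $0<r<\infty$. As $h\to0$,*
$$\sup_k|\varrho_k(f,h)|=O\big(h^{-n/(n+r)}\big).$$
*If $p\in\{0,n-1\}$ or $n\le3$, then $\varrho_k(f,h)=O(\log\frac1h)$ for each $k$.*

The logarithmic bound is attained: for a generic Morse function and $\ell_k>0$, one has $\varrho_k=\frac12\log\frac1h+O(1)$ by [LNV1]. In every remaining case, the power bound is optimal.

**Theorem 1.4.** *Let $n\ge4$, $1\le p\le n-2$ and $0\le r\le\infty$. Let $\psi(h)>0$ satisfy $\psi(h)=o(h^{-n/(n+r)})$ if $r<\infty$, and $\psi(h)=O(h^{-\varepsilon})$ for all $\varepsilon>0$ if $r=\infty$. On any $M$ of dimension $n$, there are $f\in C^r(M)$ and a sequence $h_j\to0$ such that*
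$$\ell_1(f)=1\qquad\text{and}\qquad\varrho_1(f,h_j)\ge\psi(h_j).$$

The best general bounds on $\log\lambda_k^{(p)}+2\ell_k/h$, for a fixed bar, are therefore as follows.

| Regularity of $f$ | $p\in\{0,n-1\}$ or $n\le3$ | $n\ge4$ and $1\le p\le n-2$ |
|---|---|---|
| $C^r$, $0<r<\infty$ | $O(\log\frac1h)$ | $O(h^{-n/(n+r)})$ |
| $C^\infty$ | $O(\log\frac1h)$ | $O(h^{-\varepsilon})$ for all $\varepsilon>0$ |

In the last column, the case $r=0$ of Theorem 1.4 shows that $o(1/h)$ is optimal for continuous potentials. The choice $\psi=\log^2h$ gives a smooth potential whose prefactor is smaller than every power of $h$ along a sequence.

Finally, Theorem 6.2 expresses each exponentially small nonzero eigenvalue as $h^2$ times a ratio of a capacity to a mass. The relative error is exponentially small, uniformly on a $C^0$-neighbourhood of $f$.

### 1.4 Strategy and outline of the article

We replace the induction on critical values of [LNV2] by a discretization whose mesh depends on $h$.

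* Section 2 treats finite complexes. Their singular values follow the bar code, with an error controlled by the minors of the incidence matrix. The analogy between bar codes and singular values is developed in [UsZh].
* Section 3 compares the weighted de Rham complex with a triangulation and proves Theorem 1.1. The tools are Whitney forms [Whi] and averaged integration, as in [ChWi]. Mantuano [Man] discretized the unweighted Hodge spectrum in a similar spirit.
* Section 4 proves Theorem 1.3 by piecewise polynomial approximation. This is Yomdin's method, which was applied to counting bars in [BP+].
* Section 5 proves Theorem 1.4 with a long telescope of degree two maps. Exponentially small spectral gaps of this kind are known for abstract simplicial complexes [BMN].
* Section 6 gives the formula for the prefactors.

## 2. Singular values of filtered complexes

### 2.1 Two lemmas

Let $\mu_1(X)\ge\mu_2(X)\ge\dots$ be the singular values of a matrix $X$. For $j\le\operatorname{rank}X$, let $\chi_j(X)$ be the least $\chi\ge1$ with the following property: for every invertible $j\times j$ submatrix $S$ of $X$, the nonzero entries of $S^{-1}$ have modulus in $[\chi^{-1},\chi]$.

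**Lemma 2.1.** *Let $X$ have at most $N$ rows and $N$ columns, and let $X_h=(X_{ab}e^{(x_a+y_b)/h})$ with real $x_a,y_b$. For each $j\le\operatorname{rank}X$ there is a number $L$ such that*
$$|\log\mu_j(X_h)-L/h|\le\log(N\chi_j(X))\qquad\text{for all }h>0.$$

*Proof.* We use the maximal volume argument of [GoTy]. Let $\beta$ be the minimum, over the invertible $j\times j$ submatrices $S$ of $X_h$, of the largest modulus of an entry of $S^{-1}$. Since $\mu_j(X_h)\ge\mu_j(S)=\|S^{-1}\|^{-1}$, we have $\mu_j(X_h)\ge1/(N\beta)$.

Let $V_i$ be the largest modulus of an $i\times i$ minor of $X_h$, with $V_0=1$. Cramer's rule gives $\beta\le V_{j-1}/V_j$. Take a submatrix realizing $V_{j-1}$. The entries of its Schur complement are at most $V_j/V_{j-1}$ in modulus. This complement, extended by zeros, differs from $X_h$ by a matrix of rank $j-1$. Hence $\mu_j(X_h)\le NV_j/V_{j-1}\le N/\beta$.

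Finally, $1/\beta$ is within a factor $\chi_j(X)$ of $e^{L/h}$, where
$$L=\max_S\ \min\{x_a+y_b:\ (S^{-1})_{ba}\ne0\}$$
and $S$ now runs over the invertible $j\times j$ submatrices of $X$. ∎

We shall use two bounds for matrices with entries in $\{0,\pm1\}$.

**(A)** If each row has at most $\kappa$ nonzero entries, then $\chi_j\le\kappa^{N}$. Indeed, the minors are integers, and Hadamard's inequality bounds them by $\kappa^N$.

**(B)** If each row has at most two nonzero entries, then the entries of every $S^{-1}$ lie in $\{0,\pm\frac12,\pm1\}$, so $\chi_j\le2$. To see this, let $Sx=e_i$. The equations other than the $i$-th have the form $x_a=\pm x_b$ or $x_a=0$, and their solutions form a line. The vector $(\operatorname{sign}x_a)_a$ lies on this line, so all nonzero $x_a$ have the same modulus. The $i$-th equation shows that this modulus is $1$ or $\frac12$.

Both statements also hold with columns in place of rows.

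The next lemma concerns Hilbert complexes which are either finite dimensional or the weighted de Rham complex. The Green operator is defined as in §1.2, and finite sequences of singular values are completed by zeros.

**Lemma 2.2.** *Let $W:\mathcal C\to\mathcal C'$ and $R:\mathcal C'\to\mathcal C$ be cochain maps such that $RW=1$, and such that $1-WR=dH+Hd$ in degree $p$. If $W,R,H$ have norms at most $\Lambda\ge1$, then*
$$|\log_+s_k(\mathcal C)-\log_+s_k(\mathcal C')|\le\log(2\Lambda^2)\qquad\text{for all }k.$$

*Proof.* The Green operators satisfy $G=RG'W$ and $G'=WGR+H$. Hence $s_k\le\Lambda^2s_k'$ and $s_k'\le\Lambda^2s_k+\Lambda$. ∎

### 2.2 The discrete Arrhenius law

Let $K$ be a regular CW decomposition of $M$ with $N$ cells. Set $\phi(\sigma)=\max_{\bar\sigma}f$, and filter $K$ by the subcomplexes $\{\phi\le t\}$. Give cochains the norm
$$\|x\|_h^2=\sum_\sigma x(\sigma)^2e^{-2\phi(\sigma)/h}.$$
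This defines numbers $\ell_k(K)$ and $s_k(K,h)$. Let $A$ be the matrix of the coboundary $C^p(K)\to C^{p+1}(K)$, and let $k_0$ be its rank. The entries of $A$ are $0$ or $\pm1$.

We recall Barannikov's normal form [Bar]. Order the cells so that $\phi$ is nondecreasing and faces come first. There are a basis $(e_\sigma)$ of the chains, triangular with respect to the cells, and pairs $(\sigma_j,\tau_j)_{j\le k_0}$ such that $\partial e_{\tau_j}=e_{\sigma_j}$, while $\partial e_\tau=0$ for the other $(p+1)$-cells. The finite bars of degree $p$ are the nonempty intervals $[\phi(\sigma_j),\phi(\tau_j)[$.

Here $e_\sigma$ involves only cells with $\phi\le\phi(\sigma)$, and the dual basis vector $e^*_\sigma$ involves only cells with $\phi\ge\phi(\sigma)$. So the basis $(e^{\phi(\sigma)/h}e_\sigma^*)$ is related to an orthonormal basis by a matrix which is bounded uniformly in $h$, together with its inverse. It follows that
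$$\lim_{h\to0}h\log s_k(K,h)=\ell_k(K)\quad(k\le k_0),\qquad s_k(K,h)=\ell_k(K)=0\quad(k>k_0). \tag{2}$$

For $k\le k_0$ we have $s_k(K,h)=1/\mu_{k_0-k+1}(A_h)$, where $A_h=(A_{\tau\sigma}e^{(\phi(\sigma)-\phi(\tau))/h})$. Lemma 2.1 applies, and (2) identifies its constant $L$. Thus, for all $k$ and $h$,
$$\Big|\log_+s_k(K,h)-\frac{\ell_k(K)}h\Big|\le\log\big(N\max_j\chi_j(A)\big). \tag{3}$$

## 3. Discretization of the Witten complex

In this section constants depend only on $M$. It suffices to prove Theorem 1.1 for $\delta$ smaller than such a constant.

Fix a smooth triangulation $K^0$ of $M$. Let $K_\delta$ be obtained from it by $\lceil\log_2(1/\delta)\rceil$ standard subdivisions [Whi, Appendix II]. Up to scale, the simplices have finitely many shapes. Consequently:

* there are $N\le C\delta^{-n}$ simplices, each of diameter at most $C\delta$;
* each simplex is a face of at most $C$ others;
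* the barycentric coordinates $t_i$ are $C/\delta$-Lipschitz.

### 3.1 Local operators

Consider operators between spaces of $L^2$ forms or of cochains on $K_\delta$, with their unweighted norms. Call such an operator *local* if its norm is at most $\delta^{-C}$ and it enlarges supports by at most $C\delta$. Splitting the argument into pieces supported in single simplices shows that the weighted norm of a local operator is at most
$$\delta^{-C}e^{C\omega_f(\delta)/h}. \tag{4}$$

**Proposition 3.1.** *There are local operators $W,R,H$, independent of $f$ and $h$, which satisfy the identities of Lemma 2.2 for $\mathcal C=C^\bullet(K_\delta)$ and $\mathcal C'$ the de Rham complex.*

*Proof.* **The map $W$.** The sets $\{t_i\ge\frac1{n+1}\}$ cover $M$. So there is a smooth partition of unity $(\varphi_i)$ with $\operatorname{supp}\varphi_i\subset\{t_i\ge\frac1{2n+2}\}$ and $|d\varphi_i|\le C/\delta$. Set
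$$W[i_0,\dots,i_q]^*=q!\sum_{a=0}^q(-1)^a\varphi_{i_a}\,d\varphi_{i_0}\wedge\dots\wedge\widehat{d\varphi_{i_a}}\wedge\dots\wedge d\varphi_{i_q}.$$
This map is local. For any smooth partition of unity subordinate to the open stars, one has $dW=Wd$, $W1=1$ and $\int_\sigma Wx=x(\sigma)$ [Whi, Ch. IV, §27].

**The map $R$.** Embed $M$ in a Euclidean space, let $\pi$ be the nearest point retraction, and put $\Phi_v(y)=\pi(y+v)$. For smooth $u$, let $(Ru)(\sigma)$ be the mean of $\int_\sigma\Phi_v^*u$ over the ball $|v|<c\delta$.

The maps $v\mapsto\Phi_v(y)$ are submersions, uniformly in $y$. They therefore send the normalized measure of this ball to measures with density at most $C\delta^{-n}$. Hence $R$ extends to a local operator on $L^2$. Stokes' formula and the density of smooth forms in $D^q$ give $Rd=dR$. If $c$ is small, each partition $(\varphi_i\circ\Phi_v)$ is still subordinate to the open stars, and so $RW=1$.

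**The homotopy.** The local operator $T=1-WR$ commutes with $d$ and kills constants. Starting from $H^0=0$, we construct $H^q:L^2\Lambda^q\to D^{q-1}$ such that $H^q$ and $dH^q$ are local and $T=dH^q+H^{q+1}d$ on $D^q$.

Suppose that $H^0,\dots,H^q$ have been constructed, and set $S=T-dH^q$. This operator is local and satisfies $dS=Td$ on $D^q$. It kills constants if $q=0$. If $q\ge1$ it kills exact forms, because
$$Sdw=d(Tw-H^qdw)=d\,dH^{q-1}w=0.$$
Let $U_i$ be the ball of radius $C_q\delta$ around the vertex $i$, with $C_q$ large. By locality and the Poincaré lemma, $\varphi_iSw=0$ whenever $w$ is closed on $U_i$.

On a ball, the regularized Poincaré operator is bounded from $L^2$ to $H^1$ and sends each closed form of positive degree to a primitive [CoMc]. Apply it in normal coordinates on the double of $U_i$, and multiply by a cut-off equal to $1$ on $U_i$. This gives an operator $P_i$ such that $P_i$ and $dP_i$ are local, and such that $u-P_idu$ is closed on $U_i$ for $u\in D^q$. Hence
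$$H^{q+1}=\sum_i\varphi_iSP_i\qquad\text{satisfies}\qquad H^{q+1}du=Su.$$
Both $H^{q+1}$ and $dH^{q+1}=\sum_i(d\varphi_i\wedge SP_i+\varphi_iTdP_i)$ are local. ∎

Lemma 2.2 and (4) now give
$$|\log_+s_k(f,h)-\log_+s_k(K_\delta,h)|\le C\Big(\frac{\omega_f(\delta)}h+\log\frac1\delta\Big). \tag{5}$$

### 3.2 Proof of Theorem 1.1

The filtration of $K_\delta$ is $C\omega_f(\delta)$-interleaved with the sublevel sets of $f$. Hence $|\ell_k(K_\delta)-\ell_k(f)|\le C\omega_f(\delta)$. We combine this with (5) and (3).

Each row of $A$ has $p+2$ nonzero entries, so (A) gives the general bound. If $p=0$, each row has two nonzero entries, and if $p=n-1$, each column has two. In these cases (B) gives the logarithmic bound.

There remains the case $n=3$, $p=1$. Call a matrix *tame* if it equals $Q/q$, where $q$ and the entries of $Q$ are integers bounded by $\delta^{-C}$. Call a subspace $E$ of chains or cochains of $K_\delta$ tame if every projection onto $E$ along a coordinate subspace is tame. We need three facts.

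1. *The range of a matrix $X$ as in (B), with at most two nonzero entries per row, is tame.* The projections have the form $x\mapsto X_{\bullet J}X_{IJ}^{-1}x_I$.
2. *If $E$ is tame, so is $E^\perp$.* Replace each projection $P$ by $1-P^{\mathsf T}$.
3. *If $E$ is tame and $w\notin E$ has bounded integer entries, then $E\oplus\mathbb Rw$ is tame.* Given a coordinate complement $F$ of $E\oplus\mathbb Rw$, choose $i$ such that $F\oplus\mathbb Re_i$ is a complement of $E$. Let $P$ be the corresponding projection onto $E$, and put $w'=w-Pw$. Then $w'_i\neq0$, and the projection along $F$ is $x\mapsto Px+(x-Px)_i\,w'/w'_i$.

By fact 1, the $1$-coboundaries and the $2$-boundaries are tame. The $1$-cocycles $Z^1$ and the $2$-cycles $Z_2$ are obtained from them by adding a fixed number of bounded integer vectors. Indeed, one can pull back cocycles of $K^0$ by a simplicial approximation of the identity, and subdivide cycles of $K^0$. So $Z^1$ and $B^2=Z_2^\perp$ are tame.

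Let $P_Z$ and $P_B$ be the projections onto $Z^1$ and $B^2$ given by their reduced echelon bases, with cells ordered by increasing $\phi$. Their kernels are coordinate subspaces. They send the cochain $\sigma^*$ to cochains supported on cells with $\phi\ge\phi(\sigma)$. Hence their weighted norms are at most $\delta^{-C}$ for every $h$. Let $G_K$ be the Green operator of $K_\delta$, and set
$$X=(1-P_Z)\,G_K\,P_B:\ C^2(K_\delta)\to C^1(K_\delta).$$
The singular values of $X$ for the weighted norms lie between $s_k(K_\delta,h)$ and $\delta^{-C}s_k(K_\delta,h)$.

The matrix $X$ is tame. Its entries are at most $\delta^{-C}$, by (5) for the zero potential. For the denominators, let $\theta$ be the order of the torsion subgroup of $H^2(M;\mathbb Z)$. If $v\in B^2$ is integral, then $\theta v=du$ for an integral $u$, and so $\theta Xv=(1-P_Z)u$.

Cramer's rule now gives $\chi_k(X)\le\delta^{-Ck}$ for $k\le k_0$. Lemma 2.1 applied to $X$, together with (2), gives (3) with right-hand side $Ck\log\frac1\delta$. ∎

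## 4. Accurate analysis for $C^r$ potentials

We prove Theorem 1.3. Its logarithmic part is Theorem 1.1 with $\delta=h^{1/\min(r,1)}$. For $r\le1$, its first part is Theorem 1.1 with $\delta=h^{1/(n+r)}$.

Assume from now on that $r>1$, and put $m=\lceil r\rceil$. Constants may depend on $M$, $r$ and $f$. Identify $M$ with the polyhedron $|K^0|$. Let $g$ be the Lagrange interpolant of $f$ of degree $m$ on $K_\delta$. It is continuous and polynomial on each simplex, and Taylor's formula gives
$$\|f-g\|_\infty\le C\delta^r,\qquad\text{hence}\qquad\omega_g(\delta^m)\le C\delta^r. \tag{6}$$
In this section all complexes are filtered by $\phi(e)=\max_{\bar e}g$. We shall compute the bar code of $g$ exactly with $O(\delta^{-n})$ cells, and then pass to the fine triangulation $K_{\delta^m}$ in a bounded number of steps.

### 4.1 Adapted decompositions

Call a regular CW decomposition *adapted* to $g$ if each closed cell has a characteristic homeomorphism from a simplex in which $g$ becomes affine.

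We use the triangulation theorem for functions [Cos, Theorem 4.5]. Over any real closed field, let $g$ be a continuous semialgebraic function on a closed bounded semialgebraic set, and let finitely many semialgebraic subsets be given. Then the set has a semialgebraic triangulation in which $g$ is affine on each simplex and each given subset is a union of open simplices.

Measure the complexity of a semialgebraic set by the number and the degrees of the polynomials defining it. The number and the complexity of the simplices in this theorem can be bounded in terms of the complexity of the data. Indeed, the existence of a triangulation of given complexity is a first order condition on the coefficients. If there were no bound, an ultraproduct of counterexamples would contradict the theorem over an ultrapower of $\mathbb R$.

**Lemma 4.1.** *There are adapted decompositions $L_1,\dots,L_m$, each refining the previous one, such that $L_j$ refines $K_{\delta^j}$ and each closed simplex of $K_{\delta^j}$ contains at most $C$ cells of $L_j$.*

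*Proof.* We construct $L_j$ by induction, with semialgebraic cells of bounded complexity. Treat the closed simplices $\sigma$ of $K_{\delta^j}$ by decreasing dimension. Triangulate $g|_\sigma$ compatibly with:

* the faces of $\sigma$;
* the traces on $\sigma$ of the cells of $L_{j-1}$, if $j>1$;
* the traces on $\sigma$ of the triangulations already chosen for the simplices containing $\sigma$.

These data have bounded complexity. Keep as cells the open simplices which lie in the relative interior of $\sigma$. By compatibility, the boundary of each kept cell is a union of kept cells of lower dimension. ∎

**Lemma 4.2.** *If $X$ is a subcomplex of an adapted decomposition, then $X\cap\{g\le t\}$ deformation retracts onto the subcomplex $X\cap\{\phi\le t\}$. In particular, $\ell_k(L_j)=\ell_k(g)$.*

*Proof.* Treat the cells with $\phi>t$ by decreasing dimension. In each of them, project radially to the boundary from an interior point where $g>t$. Since $g$ is affine, points of $\{g\le t\}$ stay in this set during the projection. ∎

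**Lemma 4.3.** *Let $L'$ refine $L$, both adapted to $g$ and both with at most $C$ faces per cell. Suppose that each closed cell of $L$ contains at most $\nu$ cells of $L'$. Let $\mathrm{sd}:C_\bullet(L)\to C_\bullet(L')$ be the subdivision map. There are a chain map $\Psi:C_\bullet(L')\to C_\bullet(L)$ and a homotopy $\Gamma$ such that*
$$\Psi\,\mathrm{sd}=1,\qquad 1-\mathrm{sd}\,\Psi=\partial\Gamma+\Gamma\partial .$$
*The three maps have coefficients at most $e^{C\nu}$. Each sends a cell $e$ to a combination of cells which satisfy $\phi\le\phi(e)$ and lie in the smallest closed cell $\hat e$ of $L$ containing $e$.*

*Proof.* For $e\in L'$, let $X(e)\subset L$ and $X'(e)\subset L'$ be the subcomplexes of $\hat e$ defined by $\phi\le\phi(e)$. They increase when one passes from a face of $e$ to $e$. They are contractible by Lemma 4.2, because $\hat e\cap\{g\le\phi(e)\}$ is homeomorphic to a nonempty convex set.

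We follow the acyclic carrier construction. For a vertex $e$, let $\Psi e$ be a vertex of $X(e)$. Then solve, by increasing dimension,
$$\partial\Psi e=\Psi\partial e\ \text{ in }X(e),\qquad \partial\Gamma e=e-\mathrm{sd}\,\Psi e-\Gamma\partial e\ \text{ in }X'(e).$$
Each is a solvable linear system of size at most $\nu$. Its matrix has entries $0,\pm1$, with at most $C$ nonzero entries per column. By (A), it has a solution bounded by $e^{C\nu}$ times the right-hand side. Since there are only $n+1$ dimensions, the bound on the coefficients follows.

The chain map $\Psi\,\mathrm{sd}$ fixes the vertices of $L$ and sends each cell to a multiple of itself. By induction on the dimension, it is the identity. ∎

### 4.2 End of the proof of Theorem 1.3

The complex $L_1$ has at most $C\delta^{-n}$ cells. By (3), (A) and Lemma 4.2,
$$|\log_+s_k(L_1,h)-\ell_k(g)/h|\le C\delta^{-n}.$$

Apply Lemma 4.3 to $L_j$ and $L_{j+1}$, with $\nu\le C\delta^{-n}$. The maps $\Psi,\mathrm{sd},\Gamma$ do not increase $\phi$. So their transposes have weighted norms at most $e^{C\delta^{-n}}$, for every $h$. These transposes serve as $W,R,H$ in Lemma 2.2, which gives
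$$|\log_+s_k(L_j,h)-\log_+s_k(L_{j+1},h)|\le C\delta^{-n}.$$

Next apply Lemma 4.3 to $K_{\delta^m}$ and $L_m$, with a constant function in place of $g$ and with $\nu\le C$. The resulting maps act within the simplices of $K_{\delta^m}$, on which $g$ oscillates by at most $C\delta^r$ by (6). Hence
$$|\log_+s_k(L_m,h)-\log_+s_k(K_{\delta^m},h)|\le C\big(\delta^r/h+\log\tfrac1\delta\big).$$

By (5), the same bound compares $K_{\delta^m}$ with the de Rham complex weighted by $g$. We return from $g$ to $f$ using (6), (1) and the stability theorem. Altogether,
$$\sup_k|\varrho_k(f,h)|\le C(\delta^r/h+\delta^{-n}).$$
Take $\delta=h^{1/(n+r)}$. ∎

## 5. Optimality

Fix $q$ with $2\le q\le n-2$. Let $S\subset\mathbb R^{q+1}\times\{0\}\subset\mathbb R^n$ be the boundary of the cube $[-1,1]^{q+1}$, viewed as a $q$-cycle. It lies in $\{x_n=0\}$. Let $\mathcal N(t)$ be its open $t$-neighbourhood.

### 5.1 A contractible set which almost carries a cycle

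**Lemma 5.1.** *For every $t\in\,]0,1[$ there are $c,C>0$ with the following property. For all small $\delta$, the set $\mathcal N(t/2)$ contains a compact set $T$ and a real Lipschitz $q$-cycle $z=z'+z''$ such that:*

1. *$z$ is homologous to $S$ in $\mathcal N(t/2)$;*
2. *$z'$ is supported in $T$ and has mass at most $C$, while $z''$ has mass at most $e^{-c\delta^{-n}}$;*
3. *the inclusion of the $c\delta$-neighbourhood of $T$ into $\mathcal N(t)$ is null-homotopic.*

*Proof.* **One cylinder.** Let $E$ be the unit disc of $\mathbb R^q=\mathbb C\times\mathbb R^{q-2}$, and let $\Sigma=\partial E$. For $0\le\tau\le1$, define $\gamma_\tau:\Sigma\to\mathbb R^{q+1}\subset\mathbb R^{n-1}$ by
$$\gamma_\tau(w,y)=\Big((1-\tau)\frac{w^2}{|w|}+\tau w,\ \ y,\ \ \tau(1-\tau)\operatorname{Im}w\Big),$$
where $w^2/|w|=0$ at $w=0$. Then $\gamma_1$ is the identity of $\Sigma$, and $\gamma_0:\Sigma\to\Sigma$ has degree $2$.

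For $0<\tau<1$ the map $\gamma_\tau$ is injective. Suppose that $(w,y)$ and $(w',y)$ have the same image, with $w\ne w'$. Then $|w|=|w'|$, and the first component gives $(1-\tau)(w+w')=-\tau|w|\neq0$. Thus $w+w'$ is real. The last component gives $\operatorname{Im}w=\operatorname{Im}w'$, so $w$ and $w'$ are real. This forces $w'=-w$, a contradiction.

Therefore $Y=\{(\gamma_\tau(\xi),\tau):\xi\in\Sigma,\ 0\le\tau\le1\}$ is a semialgebraic copy of the mapping cylinder of $\gamma_0$. It lies in $\mathbb B\times[0,1]$, where $\mathbb B$ is the closed ball of radius $2$ in $\mathbb R^{n-1}$.

**The telescope.** Put $Y_i=Y+(i-1)e_n$, $E_i=E\times\{i\}$ and $\Sigma_i=\partial E_i$. Orient $Y_i$ so that $\partial Y_i=\Sigma_i-2\Sigma_{i-1}$. Then
$$\zeta=E_0+\sum_{i=1}^N2^{-i}Y_i-2^{-N}E_N$$
is a cycle in the convex tube $\mathbb B\times[0,N]$.

**Folding the tube.** The point $x_0=e_{q+1}$ is the centre of a face of $S$. For some $N\ge c\delta^{-n}$, there is an embedding $J$ of the tube into the ball of radius $t/2$ around $x_0$ such that
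$$C^{-1}\delta\min(|x-x'|,1)\le|J(x)-J(x')|\le C\delta|x-x'|,$$
with $J(x)=x_0+\delta x$ for $x_n\le1$, and $J(x)_n\ge\delta$ for $x_n\ge1$. To construct it, leave $x_0$ vertically and run, row by row, through the points of a lattice of mesh $100\delta$ in a fixed small cube above $x_0$. Round off the corners of this path and take its tubular neighbourhood of radius $2\delta$.

Orient $JE_0\subset S$ like $S$, and set
$$z=S-J\zeta,\qquad z''=2^{-N}JE_N,\qquad T=\overline{S\setminus JE_0}\ \cup\ J(Y_1\cup\dots\cup Y_N).$$
Property 1 holds because $\zeta$ bounds in the tube. Property 2 follows from the formula for $\zeta$.

Collapsing the cylinders one after the other retracts $T$ onto the disc $\overline{S\setminus JE_0}$, so $T$ is contractible. At unit scale, $\delta^{-1}T$ is uniformly bi-Lipschitz to pieces of finitely many fixed compact semialgebraic sets. It is therefore locally contractible, with a modulus independent of $\delta$.

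Cover the $c\delta$-neighbourhood of $T$ by the cubes of a grid of mesh $c\delta$ which meet it. Send each vertex to a nearest point of $T$, and extend over the skeleta by local contractibility. For small $c$, this gives a map into $T$ which moves points by at most $\delta$. The straight line homotopy to this map stays in $\mathcal N(t)$. This proves property 3. ∎

### 5.2 Proof of Theorem 1.4

Take $q=p$ if $p\ge2$, and $q=n-2$ if $p=1$. We construct a function $F$, and set $f=F$ in the first case and $f=-F$ in the second. Identify an open subset of $M$ with $\mathbb R^n$.

**The potential.** Let $F_0:M\to[0,1]$ be smooth, equal to $0$ on $O=\overline{\mathcal N(1/4)}$ and to $1$ outside $\mathcal N(1/2)$. For $j\ge1$, put $t_j=4^{-j-2}$. The sets $\mathcal N(t_j)+3t_je_n$ are pairwise disjoint and contained in $O$. In the $j$-th one, take the translates $T_j,z_j$ of the objects of Lemma 5.1. Their scale $\delta_j$ will be chosen last, and constants indexed by $j$ do not depend on it.

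Put $r_j=r$ if $r<\infty$, and $r_j=j$ otherwise. Let $\kappa_j$ be a smooth cut-off with values in $[0,1]$, supported in the open $c_j\delta_j$-neighbourhood of $T_j$ and equal to $1$ on its $c_j\delta_j/3$-neighbourhood. We can arrange that $\|\kappa_j\|_{C^{r_j}}\le C_j\delta_j^{-r_j}$. Set
$$F=F_0-\sum_{j\ge1}\eta_j\delta_j^{r_j}\kappa_j,\qquad \eta_j=2^{-j}/C_j,\qquad h_j=\delta_j^{\,n+r_j}.$$
For every choice of small $\delta_j$, we have $F\in C^r$ and $|F|\le1$.

**The bar code.** We claim that no finite bar of $f$ of degree $p$ contains $0$ in its interior. This implies $\ell_1(f)\le1$.

For $t>0$, the set $X=\{F\le-t\}$ is a finite disjoint union of compact sets, each contractible in $O$ by property 3. If $f=F$, the map $H_q(X)\to H_q(\{F\le0\})$ factors through $H_q(O)$ and hence vanishes. This proves the claim in the first case.

If $f=-F$, then $p+1=n-q$. Alexander duality identifies
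$$H_{p+1}(M,M\setminus O)\to H_{p+1}(M,M\setminus X)$$
with the restriction $\check H^q(O)\to\check H^q(X)$, which vanishes. So a $p$-cycle of $\{f<0\}\subset M\setminus O$ which bounds in $M$ already bounds in $M\setminus X=\{f<t\}$. This proves the claim in the second case.

**The singular value.** Choose a compactly supported smooth $q$-form $\beta$ on $\mathbb R^n$ which is closed on $\mathcal N(1/2)$ and satisfies $\int_S\beta=1$. Then
$$\|e^{-F/h}d\beta\|_{L^2}\le Ce^{-1/h}.$$

Mollify, at scale $c_j\delta_j/3$, a chain of $\mathbb R^n$ with boundary $z_j$. The result is a compactly supported smooth $(n-q-1)$-form $\alpha$, and $\pm d\alpha$ is the mollification of $z_j$. By property 1,
$$\Big|\int d\alpha\wedge\beta\Big|=\Big|\int\alpha\wedge d\beta\Big|=1.$$
We have $F\le0$ on the support of $d\alpha$, and $F=-\eta_j\delta_j^{r_j}$ on the support of the mollification of $z_j'$. So property 2 gives
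$$\|e^{F/h_j}d\alpha\|_{L^2}\le C'_j\delta_j^{-n}\big(e^{-\eta_j\delta_j^{-n}}+e^{-c_j\delta_j^{-n}}\big).$$

The functionals $\int d\alpha\wedge\cdot$ and $\int\cdot\wedge d\beta$ vanish on closed forms. If $f=F$, apply the first to $G\,d\beta=[\beta]$. If $f=-F$, apply the second to $G\,d\alpha=[\alpha]$. In both cases,
$$1\le s_1(f,h)\,\|e^{F/h}d\alpha\|_{L^2}\,\|e^{-F/h}d\beta\|_{L^2}.$$
Hence there is $c'_j>0$ such that, for all small $\delta_j$ and whatever the other scales are,
$$\log s_1(f,h_j)\ge\frac1{h_j}+c_j'\,h_j^{-n/(n+r_j)}.$$
Choose $\delta_j$ so small that $h_j\le1/j$ and that the last term is at least $\psi(h_j)$. Theorem 1.1 then gives $\ell_1(f)\ge1$. Thus $\ell_1(f)=1$ and $\varrho_1(f,h_j)\ge\psi(h_j)$. ∎

## 6. Subexponential factors

Theorem 1.4 rules out a general prefactor of the form $Ch^\nu|\log h|^{\nu'}$. A variational formula holds nevertheless. It is an analogue, in all degrees and with multiplicities, of the capacity formula of [BGK].

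Let $f$ be continuous and let $\ell>0$ be the length of one of its finite bars of degree $p$. Let $m<m'$ be such that $\ell_j(f)=\ell$ exactly for $m<j\le m'$. For $j\le m'$, denote the bar of length $\ell_j$ by $[a_j,b_j[$.

**Definition 6.1.** An *$\varepsilon$-system* consists, for $j\le m'$, of forms $u_j\in D^p$ and of continuous linear functionals $c_j$ on $L^2\Lambda^{p+1}$ and $z_j$ on $L^2\Lambda^p$. We require that $z_j=c_j\circ d$ on $D^p$, that $z_i(u_j)=\delta_{ij}$, and that
$$\operatorname{supp}u_j\subset\{f\ge a_j-\varepsilon\},\qquad \operatorname{supp}du_j\subset\{f\ge b_j-\varepsilon\},$$
$$\operatorname{supp}z_j\subset\{f\le a_j+\varepsilon\},\qquad \operatorname{supp}c_j\subset\{f\le b_j+\varepsilon\}.$$

Such systems exist for every $\varepsilon>0$, and they do not depend on $h$. For small $\delta$, the stability theorem matches these bars with Barannikov pairs $(\sigma_j,\tau_j)$ of $K_\delta$. One can then take
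$$u_j=We^*_{\sigma_j},\qquad z_j=\langle R\,\cdot\,,e_{\sigma_j}\rangle,\qquad c_j=\langle R\,\cdot\,,e_{\tau_j}\rangle.$$

For a continuous function $g$, define two positive definite quadratic forms in $x=(x_j)_{m<j\le m'}$:
$$\mathrm{Mass}_{g,h}(x)=\min\Big\{\|u\|_{g,h}^2:\ u\in\sum_{m<j\le m'}x_ju_j+\operatorname{Span}(u_1,\dots,u_m)+Z^p\Big\},$$
$$\mathrm{Cap}_{g,h}(x)=\min\Big\{\|du\|_{g,h}^2:\ u\in D^p,\ \ z_j(u)=0\ (j\le m),\ \ z_j(u)=x_j\ (m<j\le m')\Big\}.$$
Let $\nu_1(g,h)\le\dots\le\nu_{m'-m}(g,h)$ be the eigenvalues of $\mathrm{Cap}_{g,h}$ relative to $\mathrm{Mass}_{g,h}$.

**Theorem 6.2.** *For every small enough $\varepsilon>0$ and every $\varepsilon$-system, as $h\to0$,*
$$\lambda^{(p)}_{m+j}(g,h)=h^2\,\nu_j(g,h)\,\big(1+O(e^{-\varepsilon/h})\big),\qquad1\le j\le m'-m,$$
*uniformly over the continuous functions $g$ with $\|g-f\|_\infty\le\varepsilon$.*

*Proof.* All norms are derived from $\|\cdot\|_{g,h}$. Write $X\lesssim Y$ if $X\le C'e^{C\varepsilon/h}Y$, where $C$ is absolute and $C'$ is independent of $g$ and of small $h$. By Theorem 1.1 and (1),
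$$e^{\ell_k/h}\lesssim s_k(g,h)\quad(k\le m'),\qquad s_{m'+1}(g,h)\lesssim e^{\ell_{m'+1}/h}.$$
The support conditions give
$$\|u_j\|\lesssim e^{-a_j/h},\quad\|du_j\|\lesssim e^{-b_j/h},\quad\|z_j\|\lesssim e^{a_j/h},\quad\|c_j\|\lesssim e^{b_j/h}.$$

Let $B_0\subset B^{p+1}$ be the common kernel of the $c_j$, and let $Q_0\subset L^2\Lambda^p/Z^p$ be that of the $z_j$. The vectors $e^{b_j/h}du_j$ and $e^{a_j/h}[u_j]$ identify the source and the target of $G$ with the orthogonal sums $\mathbb R^{m'}\oplus B_0$ and $\mathbb R^{m'}\oplus Q_0$. These identifications and their inverses have norms $\lesssim1$. They turn $G$ into $\operatorname{diag}(e^{\ell_j/h})\oplus G|_{B_0}$. Hence
$$\min\big(e^{\ell/h},\|G|_{B_0}\|\big)\lesssim s_{m'+1}(g,h).$$
For small $\varepsilon$, this forces $\|G|_{B_0}\|\lesssim e^{\ell_{m'+1}/h}$. Therefore $G=G_1+G_2+G_3$, where
$$G_1=\sum_{j\le m}[u_j]\otimes c_j,\qquad G_2=\sum_{m<j\le m'}[u_j]\otimes c_j,$$
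and where $\|G_2\|\lesssim e^{\ell/h}$ and $\|G_3\|\lesssim e^{\ell_{m'+1}/h}$.

Suppose that $m\ge1$, and put $E=G_2+G_3$. The operator $G_1$ has rank $m$. Its least nonzero singular value $\sigma$ satisfies $\sigma\ge s_m(g,h)-\|E\|\gtrsim e^{\ell_m/h}$.

Write $G$ in blocks with respect to $(\ker G_1)^\perp\oplus\ker G_1$ and $\operatorname{Ran}G_1\oplus(\operatorname{Ran}G_1)^\perp$. Block Gaussian elimination multiplies $G$ on each side by $1+O(\|E\|/\sigma)$ and changes the lower diagonal block by $O(\|E\|^2/\sigma)$. If $\Pi$ is the orthogonal projection onto $(\operatorname{Ran}G_1)^\perp$, we obtain
$$s_{m+j}(g,h)=\mu_j\big(\Pi G_2|_{\ker G_1}\big)+O\big(\|G_3\|+\|E\|^2/\sigma\big).$$
For $m=0$, the same formula holds without the last term.

The error, divided by $s_{m+j}(g,h)$, is $\lesssim e^{-\gamma/h}$. Here $\gamma=\min(\ell_m-\ell,\ \ell-\ell_{m'+1})>0$, with the convention $\ell_0=+\infty$. For small $\varepsilon$, this relative error is $O(e^{-\varepsilon/h})$.

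Finally, $\Pi G_2|_{\ker G_1}$ is the composition of $v\mapsto(c_j(v))_{m<j\le m'}$ and $x\mapsto\Pi\sum x_j[u_j]$. The quotient norm defined by the first map is $\mathrm{Cap}_{g,h}^{1/2}$. The norm pulled back by the second is $\mathrm{Mass}_{g,h}^{1/2}$. So the nonzero singular values of the composition are the numbers $\nu_j^{-1/2}$. ∎

## 7. Broadening the scope

The following points are not settled here.

**a) Finitely many critical values.** The potentials of Theorem 1.4 have infinitely many critical values. We do not determine the optimal remainder within the smaller class studied in [LNV2].

**b) Explicit prefactors.** Theorem 6.2 reduces the prefactors to two minimization problems, but does not evaluate them. It would be interesting to know whether they behave like powers of $h$ and $\log h$ for every real analytic potential.

**c) Boundaries.** We have worked on closed manifolds, as in the conjecture. The boundary Witten Laplacians of [LNV2] would require a relative version of Proposition 3.1.
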